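\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,a4wide,hyperref}

\swapnumbers
\newtheorem{theo}{Theorem}[subsection]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}
\newtheorem*{conj*}{Conjecture}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\newtheorem{nota}[theo]{Notation}
\newcommand{\rem}{\smallskip\noindent\textit{Remark.}~}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\newcommand{\PP}{\mathbb P}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cS}{\mathcal S}
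\newcommand{\cV}{\mathcal V}
\newcommand{\cW}{\mathcal W}
\newcommand{\cX}{\mathcal X}
\newcommand{\fn}{\mathfrak n}
\newcommand{\St}{\mathrm{St}}
\newcommand{\bSt}{\mathbf{St}}
\newcommand{\Old}{\mathrm{Old}}
\newcommand{\Fl}{\mathrm{Fl}}
\newcommand{\Fr}{\mathrm{Fr}}
\newcommand{\tors}{\mathrm{tors}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\gr}{gr}

\title{Torsion growth for compact ball quotients at prime level}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Bergeron and Venkatesh predict that the torsion in the homology of congruence covers of a compact arithmetic quotient of the complex ball grows subexponentially with the volume. We prove this in every dimension and every degree, with a power saving, for the covers of Iwahori level at one or several large primes of degree one. The estimate comes from an integral level lowering statement: the cohomology with coefficients in the Steinberg lattice of $GL_n(\F_p)$ vanishes below the middle degree modulo every prime $\ell$, including $\ell=p$.
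\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

Let $\Gamma$ be a cocompact arithmetic subgroup of a semisimple group $G/\Q$, and let $M$ be a $\Gamma$-stable lattice in an algebraic representation of $G$. Lifting a triangulation shows that $\log|H_i(\Delta,M)_{\tors}|$ is at most a constant times $[\Gamma:\Delta]$ when $\Delta$ runs over the subgroups of finite index. Since torsion classes carry Galois representations, one would like to know when this order of magnitude is reached. The expected answer depends on the symmetric space $G(\mathbb R)/K_\infty$ and on the difference $\delta(G)$ between the absolute ranks of $G(\mathbb R)$ and $K_\infty$.

\begin{conj*}[Bergeron--Venkatesh, cf.\ \cite{BV} Conjecture 1.3]
Let $(\Gamma_k)$ be a decreasing sequence of congruence subgroups of $\Gamma$ with trivial intersection. Then
$$\lim_{k\to\infty}\frac{\log|H_i(\Gamma_k,M)_{\tors}|}{[\Gamma:\Gamma_k]}$$
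exists, and it is zero unless $\delta(G)=1$ and $2i+1=\dim G(\mathbb R)/K_\infty$.
\end{conj*}

On the basis of computations, Ash, Gunnells, McConnell and Yasaki \cite{AGMY} proposed to drop the assumption that the subgroups are nested, and singled out the case of prime level. The vanishing of the limit is known in degree one for many lattices of higher rank, cf.\ \cite{AGN} and \cite{Slu}, and in degrees below the $\Q$-rank for non-uniform lattices, cf.\ \cite{ABFG}. These methods do not apply to cocompact lattices of rank one. The analytic method of \cite{BV} controls an alternating sum over all degrees, which for a manifold of even dimension does not bound the individual terms.

Our aim is to treat cocompact arithmetic lattices in $SU(d,1)$, for which $\delta(G)=0$, at prime Iwahori level. Such a lattice comes with a CM field $F$, and a place $v$ with $F_v=\Q_p$ gives a reduction map $\Gamma\to SL_{d+1}(\F_p)$. Let $\Gamma_0(v)$ be the preimage of a Borel subgroup. The precise statement is Theorem \ref{theo-main}; in the simplest case it says that, for $p$ large and in all degrees,
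$$\log|H_i(\Gamma_0(v),M)_{\tors}|\leq C\,\frac{[\Gamma:\Gamma_0(v)]}{p}.$$

Such a bound requires control of all primes $\ell$ and of all Hecke eigensystems at once. The vanishing theorems of Boyer \cite{Boy1}, Caraiani--Scholze \cite{CS} and Koshikawa \cite{Kos} concern suitable maximal ideals of the Hecke algebra, and do not measure what is left at the other ones. Those of Lan--Suh \cite{LS} involve no localization, but they need a level prime to $\ell$ and a regular weight which is small compared with $\ell$; cf.\ also \cite{Ale} and \cite{LP} for results on coherent cohomology and on rational completed cohomology.

What we prove instead is that, up to the middle degree, all the torsion of level $\Gamma_0(v)$ is accounted for by larger parahoric subgroups. The obstruction to lowering the level in this sense is the cohomology of $\Gamma$ with coefficients in the Steinberg lattice of $GL_{d+1}(\F_p)$. We show that it vanishes modulo $\ell$ in degrees $<d$, by working on the reduction of the Shimura variety modulo $p$.
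\begin{itemize}
\item For $\ell\neq p$, we compare the nearby cycles of the semistable models at all parahoric levels, and then use the fact that the Newton strata are affine.
\item For $\ell=p$, the Steinberg representation is algebraic, of a weight too large for \cite{LS}. Integral $p$-adic Hodge theory reduces the problem to the coherent cohomology of $d+1$ explicit vector bundles. After a Frobenius pullback, the conjugate filtration identifies these with restrictions of homogeneous bundles on a projective bundle, whose cohomology can be bounded uniformly in $p$.
\end{itemize}

The conjecture is not settled here for other families of congruence subgroups of these lattices. We do not treat principal level, places inert in $F$, or places of higher degree.

\section{Steinberg coefficients and growth of torsion}

Throughout, $d\geq2$ and $n=d+1$.

\subsection{The Steinberg representation of $GL_n(\F_p)$}

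For $J\subset\{1,\dots,d\}$, let $\Fl_J$ be the set of flags in $\F_p^n$ whose set of dimensions is $J$, and let $\Fl$ be the set of complete flags. The groups of functions $C^s=\bigoplus_{|J|=s}\Z^{\Fl_J}$, $0\leq s\leq d$, form the augmented cochain complex of the Tits building. By the Solomon--Tits theorem it is exact in degrees $<d$, and its cohomology in degree $d$ is free.

\begin{defi}\label{def-st}
The \emph{old lattice} $\Old\subset\Z^{\Fl}$ is the image of $C^{d-1}$. The \emph{Steinberg lattice} is $\St=\Z^{\Fl}/\Old$.
\end{defi}

Thus $\Old$ is resolved by the truncated complex $C^{<d}$. Since $|\Fl_J|\leq|\Fl|/(p+1)$ for $|J|<d$, we have
\begin{equation}\label{eq-rank}
\operatorname{rank}C^{<d}\leq 2^d|\Fl|/p .
\end{equation}

In the rest of this paragraph $p\geq 2n$ and $k=\overline\F_p$. Let $V$ be the standard representation of the algebraic group $GL_n$, and let $\bSt$ be the simple module of highest weight $(p-1)(d,\dots,1,0)$. We use the following facts, cf.\ \cite{Hum} and \cite{Jan} II.3.18.
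\begin{itemize}
\item $\bSt$ is defined over $\F_p$, and its restriction to $GL_n(\F_p)$ is $\St\otimes\F_p$. This restriction is unchanged by the automorphism $g\mapsto{}^tg^{-1}$.
\item $\bSt$ is a Weyl module, so that it is the indecomposable tilting module of its highest weight.
\item $\bSt$ is free of rank one over the restricted enveloping algebra of the strictly upper triangular matrices.
\end{itemize}

\begin{nota}
Let $Q$ be the standard representation of $GL_d$, and $\bSt_d$ the simple $GL_d$-module of highest weight $(p-1)(d-1,\dots,0)$. For $0\leq a\leq d$ put
$$W_a=\bSt_d\otimes(\det Q)^{p-1}\otimes\bigl(\textstyle\bigwedge^aQ^\vee\bigr)^{(1)},$$
where $(1)$ is the Frobenius twist. For a representation $E$ of $GL_r$ and a vector bundle or local system $\cV$ of rank $r$, we write $E(\cV)$ for the associated object.
\end{nota}

\begin{lemm}\label{lem-n}
Write $V=Q\oplus U$ with $\dim U=1$, and let $\fn=\Hom(U,Q)$, an abelian Lie subalgebra of $\mathfrak{gl}_n$. As a representation of $GL(Q)\times GL(U)$,
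$$H^a(\fn,\bSt)\simeq W_a\otimes U^{pa}.$$
\end{lemm}

\begin{proof}
Let $R=\mathrm{Sym}\,\fn$, and let $\bar R$ be its quotient by the $p$-th powers of the elements of $\fn$. This is the restricted enveloping algebra of $\fn$, so $\bSt$ is free, hence injective, over $\bar R$. The Koszul complex gives $\mathrm{Tor}^R_a(\bar R,k)=\bigwedge^a\fn^{(1)}$, with trivial action of $\fn$. We get equivariant isomorphisms
$$H^a(\fn,\bSt)=\mathrm{Ext}^a_R(k,\bSt)=\Hom_{\bar R}\bigl(\mathrm{Tor}^R_a(\bar R,k),\bSt\bigr)=\bSt^{\fn}\otimes\bigl(\textstyle\bigwedge^a\fn^\vee\bigr)^{(1)}.$$
By freeness, $\bSt^{\fn}$ has dimension $p^{d(d-1)/2}$. It contains the invariants of the unipotent group with Lie algebra $\fn$. By \cite{Jan} II.2.11, these form the simple module of the Levi subgroup with the same highest weight as $\bSt$, namely $\bSt_d\otimes(\det Q)^{p-1}$. The dimensions agree, and the lemma follows.
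\end{proof}

\begin{lemm}\label{lem-proj}
Let $m_0=d(p-1)$. Some element of $\F_p[GL_{m_0}(\F_p)]$ acts on $\bigwedge^*(V\otimes\F_p^{m_0})$ as an idempotent whose image is isomorphic to $\bSt$ and lies in degree $w=(p-1)nd/2$.
\end{lemm}

\begin{proof}
The exterior algebra has the direct summand $\bigotimes_{i=1}^d(\bigwedge^iV)^{\otimes(p-1)}$, of degree $w$. This is a tilting module with the same highest weight as $\bSt$, so $\bSt$ is a direct summand of it, over $k$ and therefore over $\F_p$.

By skew Howe duality, every $GL_n$-endomorphism of $\bigwedge^*(V\otimes k^{m_0})$ is a linear combination of elements of $GL_{m_0}(k)$, cf.\ \cite{Don} \S3 and \cite{AR}. An elementary matrix with parameter $z$, and a diagonal matrix with one entry $z$ and the others $1$, act by polynomials of degree $\leq n$ in $z$. By interpolation at $n+1$ points of $\F_p^\times$, they lie in the $k$-span of $GL_{m_0}(\F_p)$. This span is thus the whole commutant. The same then holds over $\F_p$ by linear algebra.
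\end{proof}

Let $\PP^d$ be the space of one-dimensional quotients of $V$, with tautological sequence $0\to\cS\to V\otimes\cO\to\cO(1)\to0$.

\begin{lemm}\label{lem-bott}
Let $0\leq a\leq d$ and $0\leq j\leq p-n-1$. The $GL_n$-module
$$E^i_{a,j}=H^i\bigl(\PP^d,W_a(\cS)\otimes\cO(pa+j)\bigr)$$
is zero for $i<d-a$. For every $i$, the coordinates of its weights have absolute value at most $np$.
\end{lemm}

\begin{proof}
On the variety of flags $V=V^0\supset V^1\supset\cdots$, put $\cL(\lambda)=\bigotimes_{i=0}^d(V^i/V^{i+1})^{\lambda_i}$. This bundle has sections when $\lambda$ is decreasing. We use the same convention for $GL_d$. Put $\delta=d-a$, $\rho_d=(d-1,\dots,0)$, $\mathbf 1=(1,\dots,1)\in\Z^d$ and
$$y=(a+1,a+2,\dots,d,\ a-1,a-2,\dots,0)\in\Z^d .$$
Reversing the first $\delta$ entries of $y$ and subtracting $\mathbf 1+\rho_d$ gives $(0,\dots,0,-1,\dots,-1)$, the highest weight of $\bigwedge^aQ^\vee$. Bott's theorem holds for this weight, which lies in the lowest alcove (\cite{Jan} II.5.5). So on the flag variety of $Q$, the cohomology of $\cL(y-\mathbf 1-\rho_d)$ is $\bigwedge^aQ^\vee$, placed in degree $\binom\delta2$.

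The Andersen--Haboush theorem (\cite{Jan} II.3.19) states that
$$H^i\bigl(\cL((p-1)\rho_d+p\mu)\bigr)\simeq\bSt_d\otimes H^i(\cL(\mu))^{(1)}.$$
It follows that the cohomology of $\cL(py-\mathbf 1-\rho_d)$ is $W_a$, placed in degree $\binom\delta2$. Hence, on the flag variety of $V$,
$$E^i_{a,j}=H^{i+\binom\delta2}(\cL(\lambda)),\qquad \lambda=(pa+j,\ py-\mathbf 1-\rho_d).$$

With $\rho=(d,\dots,0)$ we have $\lambda+\rho=(pa+j+d,\ py-\mathbf 1)$. Its first $\delta+1$ entries are strictly increasing, because $j+d<p-1$. Forgetting $V^1,\dots,V^\delta$ is a fibration in flag varieties of $GL_{\delta+1}$, of dimension $\binom{\delta+1}2$. By Serre duality and Kempf's vanishing theorem, $\cL(\lambda)$ has only top cohomology on the fibres. Thus $H^i(\cL(\lambda))=0$ for $i<\binom{\delta+1}2=\binom\delta2+\delta$, which is the first assertion.

Let $\lambda^++\rho$ be the decreasing rearrangement of $\lambda+\rho$. The entries of $\lambda^+$ lie in $[-1,np]$. By the strong linkage principle (\cite{Jan} II.6.13), every composition factor of $H^i(\cL(\lambda))$ has highest weight $\leq\lambda^+$. This gives the second assertion.
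\end{proof}

\subsection{Congruence subgroups of Iwahori level}\label{par-groups}

Let $F$ be a CM field and $D$ a central simple $F$-algebra of degree $n$, with an involution of the second kind. Let $G/\Q$ be the restriction of scalars of the corresponding special unitary group. We assume that
\begin{itemize}
\item $G(\mathbb R)$ is the product of $SU(d,1)$ and of compact factors;
\item $G$ is anisotropic over $\Q$.
\end{itemize}
We \emph{fix} a subgroup $\Gamma$ of finite index in a neat congruence subgroup of $G(\Q)$. The quotient $X$ of the $d$-dimensional complex ball by $\Gamma$ is a projective manifold and a classifying space for $\Gamma$. Every cocompact arithmetic lattice in $SU(d,1)$ has a subgroup of finite index of this form.

Let $B=D^{op}$. Fix an order $\cO_B\supset\cO_F$ and a lattice $\Lambda\subset D$ stable under $\Gamma$ and $\cO_B$. For $m\geq1$, let $\Gamma(m)$ be the kernel of the action of $\Gamma$ on $\Lambda/m\Lambda$.

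We denote by $N$ a positive integer, divisible by the discriminants of $F$ and of $\cO_B$. It will be enlarged finitely many times, in a way that depends only on $\Gamma$ and on the coefficient lattice $M$. By strong approximation, we may assume that the closure of $\Gamma$ in $G(\mathbb A_f)$ contains $\prod_{p\nmid N}G(\Z_p)$.

\begin{defi}
A place $v$ of $F$, of residue characteristic $p=p_v$, is \emph{admissible} if $F_v=\Q_p$ and $p\nmid N$.
\end{defi}

For such a place, $\cO_B\otimes_{\cO_F}\cO_{F_v}\simeq M_n(\Z_p)$ is a direct factor of $\cO_B\otimes\Z_p$. Choose a primitive idempotent $e_v$ in it. The action on $e_v(\Lambda/p\Lambda)\simeq\F_p^n$ is a homomorphism $\Gamma\to GL_n(\F_p)$ with image $SL_n(\F_p)$.

\begin{nota}
We write $\Fl_v$, $C^\bullet_v$, $\Old_v$, $\St_v$ for the objects of Definition \ref{def-st} with the resulting action of $\Gamma$. If $S$ is a finite set of admissible places with distinct residue characteristics, $\Gamma_0(S)$ is the stabilizer in $\Gamma$ of a point of $\prod_{v\in S}\Fl_v$.
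\end{nota}

\subsection{Statement of the main theorem}

Let $M$ be a $\Gamma$-stable lattice in a finite-dimensional algebraic representation of $G$ over $\Q$, for instance $M=\Z$.

\begin{theo}\label{theo-main}
There are constants $C$ and $p_0$, depending only on $\Gamma$ and $M$, with the following property. Let
\begin{itemize}
\item $S$ be a finite set of admissible places whose residue characteristics are distinct and at least $p_0$;
\item $\Gamma'\subset\Gamma$ be a subgroup containing $\Gamma(m)$, for some $m$ prime to these characteristics.
\end{itemize}
Put $\Delta=\Gamma'\cap\Gamma_0(S)$ and $\varepsilon(S)=\prod_{v\in S}(2^n/p_v)$. Then
\begin{enumerate}
\item $\log|H_i(\Delta,M)_{\tors}|\leq C\,\varepsilon(S)\,[\Gamma:\Delta]$ for every $i$;
\item $\dim_{\F_\ell}H_i(\Delta,M/\ell M)\leq C\,\varepsilon(S)\,[\Gamma:\Delta]$ for every $i\neq d$ and every prime $\ell$.
\end{enumerate}
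\end{theo}

\rem For $\Delta=\Gamma_0(v)$ the index is of order $p^{nd/2}$, so both bounds are $O\bigl([\Gamma:\Delta]^{1-\frac2{nd}}\bigr)$.

\begin{coro}
For any sequence $(\Delta_k)$ of subgroups as in the theorem, nested or not, such that $\prod_{v\in S_k}p_v\to\infty$, we have
$$\lim_{k\to\infty}\frac{\log|H_i(\Delta_k,M)_{\tors}|}{[\Gamma:\Delta_k]}=0\quad\text{for all } i.$$
Moreover $\dim H_i(\Delta_k,\F_\ell)/[\Gamma:\Delta_k]$ tends, uniformly in $\ell$, to $(-1)^d\chi(X)$ if $i=d$ and to $0$ otherwise.
\end{coro}

Indeed $\varepsilon(S_k)\to0$, and the case $i=d$ of the last assertion follows from the multiplicativity of the Euler characteristic. Theorem \ref{theo-main} will be deduced in \S\ref{par-count} from the following statement, which involves no localization at an ideal of the Hecke algebra.

\begin{theo}\label{theo-van}
There is $p_0$, depending only on $\Gamma$ and $M$, with the following property. Let $v$ be an admissible place with $p=p_v\geq p_0$, and let $P$ be a lattice with an action of $\Gamma/\Gamma(m)$, where $p\nmid m$. Then for every prime $\ell$, equal to $p$ or not,
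$$H^i(\Gamma,\St_v\otimes M\otimes P\otimes\F_\ell)=0\quad\text{for } i<d .$$
\end{theo}

\rem The corresponding statement above the middle degree is false. The group $H^{2d}(\Gamma,\St_v)$ is the group of coinvariants of $\St_v$, which is $\Z/(p+1)$.

\section{Geometry of compact unitary Shimura varieties}

\subsection{The smooth model}\label{par-model}

The manifold $X$ is a finite \'etale cover of a connected component of a Shimura variety of PEL type, cf.\ \cite{Kot} \S5. After enlarging $N$, there are a number field $K\subset\mathbb C$ and a smooth projective model $\cX$ of $X$ over $\cO_K[1/N]$, which is \'etale over Kottwitz's moduli scheme. It carries an abelian scheme $f:A\to\cX$ with an action of $\cO_B$ and a polarization of invertible degree. Over $\mathbb C$ the homology of $A$ is the local system $\Lambda$.

We may assume that $K$ is unramified outside $N$, contains all conjugates of $F$ and splits $B$ at each of them. There is an embedding $\tau:F\to K$ such that the $\tau$-component of $\Lie A$ has rank $n$. For an embedding other than $\tau$ and $\bar\tau$, the corresponding component has rank $0$ or $n^2$.

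\begin{nota}
Let $\cH=H^1_{dR}(A/\cX)$, and let $H\subset\cH$ be the image of a primitive idempotent of $\cO_B\otimes_{\cO_F,\tau}\cO_K[1/N]$. It has rank $n$, and we write its Hodge filtration as
$$0\to\omega\to H\to\cQ\to0,\qquad \operatorname{rank}\omega=1,\quad\operatorname{rank}\cQ=d .$$
\end{nota}

The Kodaira--Spencer map is an isomorphism from the tangent bundle onto $\Hom(\omega,\cQ)$. In particular the canonical bundle is $\omega^n\otimes(\det H)^{-1}$. Over $\mathbb C$ the canonical bundle is ample and $\det H$ is flat, so $\omega$ is ample. We enlarge $N$ so that $\omega$ is ample on $\cX$.

Let now $v$ be admissible, $k=\overline\F_p$ and $W=W(k)$. Choose $\cO_K[1/N]\to W$ whose composite with $\tau$ induces $v$. \emph{In what follows, $Y$ denotes any finite \'etale cover of $\cX_W$}, with special fibre $Y_k$ and geometric generic fibre $Y_{\bar\eta}$.

As primitive idempotents are conjugate, $H$ is identified over $Y$ with the image of $e_v$. Since $e_v$ lies in $\cO_B\otimes\Z_p$, it commutes with Frobenius and Verschiebung. The conjugate filtration therefore gives an exact sequence on $Y_k$
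\begin{equation}\label{eq-conj}
0\to\Fr^*\cQ\to H\to\omega^p\to0,
\end{equation}
where $\Fr$ is the absolute Frobenius.

The $p$-divisible group $\cG=e_vA[p^\infty]$ has height $n$ and dimension $1$, and its cotangent bundle is $\omega$. The factor of $A[p^\infty]$ at the conjugate of $v$ is dual to the factor at $v$. The remaining factors are rigid, because their Hodge filtration is determined by the action of $\cO_F$. By the Serre--Tate theorem, the completion of $Y$ at a closed point $x$ is thus the universal deformation space of $\cG_x$.

For $1\leq h\leq n$, let $Y^{\geq h}$ (resp.\ $Y^{=h}$) be the reduced subscheme of $Y_k$ on which the connected part of $\cG$ has height $\geq h$ (resp.\ $h$).

\begin{lemm}[cf.\ \cite{HT} \S III.4 and \cite{Ito}]\label{lem-affine}
The stratum $Y^{=h}$ is smooth, affine and of pure dimension $n-h$.
\end{lemm}

\begin{proof}
In Lubin--Tate coordinates, $Y^{\geq h}$ is defined by the vanishing of $h-1$ parameters. On it, the coefficient of $T^{p^h}$ in the multiplication by $p$ of the formal group is a section of the ample bundle $\omega^{p^h-1}$. The non-vanishing locus of this section is $Y^{=h}$.
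\end{proof}

\subsection{Parahoric level and nearby cycles}\label{par-parahoric}

For $J\subset\{1,\dots,d\}$, put $r=|J|+1$. Let $\pi_J:Y_J\to Y$ classify the chains
$$0=\cK_0\subset\cK_1\subset\dots\subset\cK_r=\cG[p]$$
of finite locally free subgroups whose intermediate terms have orders $p^j$, $j\in J$. On the generic fibre, $\pi_J$ is the covering attached to $\Fl_J$.

Over a geometric point $x$ of $Y^{=h}$, a subgroup of $\cG_x[p]$ is the product of the kernel of the $a$-th iterate of Frobenius, $0\leq a\leq h$, and of a subspace $U$ of the \'etale part. These subgroups thus form the lattice
\begin{equation}\label{eq-poset}
\cP=\{0,1,\dots,h\}\times\{\text{subspaces of }\F_p^{n-h}\}.
\end{equation}
In particular the projective morphism $\pi_J$ is finite.

Let $T_i:\Lie(\cG/\cK_{i-1})\to\Lie(\cG/\cK_i)$ be the natural map of line bundles. Then $T_r\cdots T_1=p$. At a point $y=(a_i,U_i)_i$ of the special fibre, $T_i$ vanishes if and only if $a_i>a_{i-1}$. The following is in \cite{TY} \S3 for Iwahori level. The parahoric version, together with its integral nearby cycles, is used in \cite{Boy2} to follow torsion classes as the level varies.

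\begin{prop}\label{prop-ss}
The scheme $Y_J$ is strictly semistable over $W$. At each point of the special fibre, those $T_i$ which vanish form part of a regular system of parameters.
\end{prop}

\begin{proof}
We recall the reason. By the Serre--Tate theorem and \cite{RZ2} Chapter 3, the completed local rings of $Y_J$ are those of the local model, compatibly with the $T_i$. To describe the local model, partition a basis of $W^n$ into blocks $B_1,\dots,B_r$. Consider the periodic chain $(\Lambda_i)_{i\in\Z/r}$ of copies of $W^n$, in which $\Lambda_{i-1}\to\Lambda_i$ multiplies $B_i$ by $p$ and fixes the other blocks. The local model classifies compatible invertible quotients $\cL_i$ of the $\Lambda_i$.

Such a system amounts to maps $T_i:\cL_{i-1}\to\cL_i$ with product $p$, together with the images in $\cL_i$ of the vectors of $B_i$. These images are subject only to the open condition of surjectivity. So the local model is smooth over the quotient of $\{T_1\cdots T_r=p\}$ by $\mathbb G_m^r$.
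\end{proof}

Let $\ell\neq p$; we ignore Tate twists. The nearby cycles of a strictly semistable scheme are given by
\begin{equation}\label{eq-psi}
R^j\Psi\F_\ell=\textstyle\bigwedge^jR^1\Psi\F_\ell,\qquad R^1\Psi\F_\ell=\operatorname{Coker}\Bigl(\F_\ell\to\bigoplus_i\F_{\ell,\{T_i=0\}}\Bigr),
\end{equation}
where the $i$-th generator is the Kummer class $[T_i]$, cf.\ \cite{RZ1} and \cite{Ill} \S3.

\subsection{A vanishing lemma uniform in $p$}\label{par-size}

Fix an integer $t\geq0$ and put $\cB=(\gr\cH)^{\otimes t}$, the grading being that of the Hodge filtration.

After enlarging $K$, there is a finite surjection $g:X'\to\cX_K$, with $X'$ smooth and projective, such that $g^*\cQ$ and $g^*\cB$ have filtrations with invertible quotients. To construct it, start from the product of the two full flag bundles and cut by general hypersurfaces, as in \cite{KV}. Containing a given subvariety of positive dimension imposes at least $m+1$ conditions on a hypersurface of degree $m$. So a general hypersurface of degree $m>d$ is smooth and contains no positive-dimensional component of a fibre, and each cut lowers the maximal fibre dimension by one.

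Let $\cM_1,\cM_2,\dots$ be these finitely many line bundles, together with $g^*\omega$. Choose $c\geq1$ such that all $g^*\omega^c\otimes\cM_i^{\pm1}$ are ample. We enlarge $N$ so that all these data and properties extend over $\cO_K[1/N]$, and so that $\deg g$ is invertible.

\begin{defi}
A vector bundle on $Y_k$ has \emph{size at most $b$} if its pullback to $Y'_k=Y_k\times_{\cX}X'$ has a filtration with quotients of the form $\bigotimes_i\cM_i^{m_i}$, where $\sum_i|m_i|\leq b$.
\end{defi}

Sizes add under tensor products and are multiplied by $p$ under $\Fr^*$. The bundles $\cB$ and $\cQ$ have size at most $1$, and $\Omega^1=\omega\otimes\cQ^\vee$ has size at most $2$. The pullback of $H$ has a full flag. Hence, if all weights $\mu$ of a $GL_n$-module $E$ satisfy $\sum|\mu_i|\leq b$, then $E(H)$ has size at most $b$.

\begin{lemm}\label{lem-size}
Suppose $p>d$. If $\cV$ has size at most $b$ and $m>cb$, then $H^i(Y_k,\cV\otimes\omega^{-m})=0$ for $i<d$.
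\end{lemm}

\begin{proof}
The map $Y'_k\to Y_k$ is finite flat of degree prime to $p$, so it is enough to prove the vanishing on $Y'_k$. There the bundle is filtered by inverses of ample line bundles. As $Y'_k$ is smooth, projective, of dimension $d<p$ and lifts to $W$, Kodaira vanishing holds on it, cf.\ \cite{DI} Corollary 2.8.
\end{proof}

Let us now reduce Theorem \ref{theo-van} to two statements about $Y$. By the Hochschild--Serre spectral sequence, it is enough to prove that $H^i(\Gamma(m),\St_v\otimes M/\ell M)=0$ for $i<d$, and we may replace $m$ by any multiple prime to $p$. We take for $Y$ the scheme of trivializations of $A[m]$, whose geometric generic fibre is a union of copies of the ball quotient attached to $\Gamma(m)$.
\begin{itemize}
\item If $\ell\neq p$, we multiply $m$ by a power of $\ell$ so that $\Gamma(m)$ acts trivially on $M/\ell M$. The result is then Proposition \ref{prop-l}.
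\item If $\ell=p$, note that $\Lambda\otimes\Q$ is a faithful self-dual representation of the semisimple group $G$. After enlarging $N$, the module $M[1/N]$ is therefore a direct summand of a finite sum of modules $(\Lambda^\vee)^{\otimes t}[1/N]$. The result is then Proposition \ref{prop-p}, applied to finitely many $t$.
\end{itemize}

\section{Proof of the main theorem}

\subsection{Nearby cycles of the Steinberg local system}

\begin{prop}\label{prop-l}
For $\ell\neq p$, we have $H^i(Y_{\bar\eta},\St_v\otimes\F_\ell)=0$ for $i<d$.
\end{prop}

The local input is the next lemma. It is an elementary analogue, with torsion coefficients, of the theorem of Arkhipov and Bezrukavnikov \cite{AB} that Whittaker averages of central sheaves are tilting. The passage from local to global through the affine Newton strata is as in \cite{Boy1}.

\begin{lemm}\label{lem-stalk}
The restriction of $R^j\Psi(\St_v\otimes\F_\ell)$ to $Y^{=h}$ is locally constant, and it is zero for $j\neq h-1$.
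\end{lemm}

\begin{proof}
The complex $C^\bullet_v\otimes\F_\ell$ is quasi-isomorphic to $(\St_v\otimes\F_\ell)[-d]$. As the $\pi_J$ are finite, we get a spectral sequence of sheaves on $Y_k$
$$E_1^{s,j}=\bigoplus_{|J|=s}\pi_{J*}R^j\Psi\F_\ell\ \Longrightarrow\ R^{s+j-d}\Psi(\St_v\otimes\F_\ell).$$

\emph{Local constancy.} Over the perfection $Z$ of $Y^{=h}$, the group $\cG[p]$ is the product of its connected part and of an \'etale part. For each sequence $(a_i)$, the chains $(U_i)$ of subspaces of the \'etale part with the required dimensions form a finite \'etale $Z$-scheme. By \eqref{eq-poset}, the disjoint union of these schemes maps to $Y_J\times_YZ$ by a finite morphism which is bijective on geometric points, that is, by a universal homeomorphism. On each piece the set of vanishing $T_i$ is constant, so the sheaves \eqref{eq-psi} are constant there. Hence the $E_1^{s,j}$ are locally constant on $Y^{=h}$, and so is the abutment.

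\emph{The stalks of $E_1$.} Let $x$ be a closed point of $Y^{=h}$. A point $y$ of $Y_J$ above $x$ is a chain $(a_i,U_i)_{0<i<r}$ in $\cP$, not containing the least or the greatest element. Let $A(y)$ be the set of those $a\in\{1,\dots,h-1\}$ which occur among the $a_i$. For $a\in A(y)$, choose $i$ with $a_i=a$ and put $t_a=[T_i\cdots T_1]$.

The class $t_a$ does not depend on $i$, because units of the strict henselization are $\ell$-th powers. By \eqref{eq-psi}, the $t_a$ form a basis of $(R^1\Psi\F_\ell)_y$. Since $T_i\cdots T_1$ is the map $\Lie\cG\to\Lie(\cG/\cK_i)$, pullback from a subchain sends $t_a$ to $t_a$. Therefore
$$(E_1^{\bullet,j})_x=\bigoplus_{A\subset\{1,\dots,h-1\},\ |A|=j}C_A^\bullet .$$
Here $C^s_A$ is the space of $\F_\ell$-valued functions on the chains $y$ of $s$ elements such that $A\subset A(y)$, and the differential is the simplicial coboundary.

\emph{The complexes $C_A^\bullet$.} For $A'\subset A$, let $\cP_{A'}$ be the lattice obtained from $\cP$ by deleting the pairs $(a,U)$ with $a\in A'$. Let $C^\bullet(\cP_{A'})$ be the augmented cochain complex of its proper part, graded by the number of elements of a chain. The sequence
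$$0\to C_A^\bullet\to C^\bullet(\cP)\to\bigoplus_{|A'|=1}C^\bullet(\cP_{A'})\to\dots\to C^\bullet(\cP_A)\to0$$
is exact, as one checks separately on each chain.

The lattice $\cP_{A'}$ has the form \eqref{eq-poset}, with first factor isomorphic to $\{0,\dots,h'\}$, where $h'=h-|A'|$. If $h'\geq2$, the order-preserving maps
$$(a,U)\ \geq\ (\min(a,1),U)\ \leq\ (1,U)\ \geq\ (1,0)$$
contract its proper part, so $C^\bullet(\cP_{A'})$ is acyclic. Thus $C_A^\bullet$ is acyclic for $|A|<h-1$.

For $|A|=h-1$, only $A'=A$ contributes. The lattice $\cP_A$ is geometric of rank $n-h+1$. By Folkman's theorem \cite{Fol}, the cohomology of $C^\bullet(\cP_A)$ is concentrated in the top degree $n-h$. That of $C^\bullet_A$ is then concentrated in degree $(n-h)+(h-1)=d$. So the only non-zero stalk on the second page is that of $E_2^{d,h-1}$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop-l}]
By Lemma \ref{lem-affine}, Artin vanishing and Poincar\'e duality, a local system on $Y^{=h}$ has no compactly supported cohomology in degrees $<n-h$. By Lemma \ref{lem-stalk},
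$$H^i_c\bigl(Y^{=h},R\Psi(\St_v\otimes\F_\ell)\bigr)=0\quad\text{for } i<(n-h)+(h-1)=d .$$
The strata cover $Y_k$, and $Y$ is proper over $W$. The proposition follows.
\end{proof}

\subsection{Passage to coherent cohomology when $\ell=p$}

We keep $t$, $\cB$ and $c$ as in \S\ref{par-size}, and we assume that
\begin{equation}\label{eq-large}
p>2cn^2+n+1\qquad\text{and}\qquad p>2\dim A+1,
\end{equation}
where $\dim A$ is the relative dimension. These conditions do not depend on $Y$.

\begin{prop}\label{prop-p}
We have $H^i\bigl(Y_{\bar\eta},\St_v\otimes(R^1f_*\F_p)^{\otimes t}\bigr)=0$ for $i<d$.
\end{prop}

\begin{nota}
For $0\leq a\leq d$, let $\cW_a$ be the vector bundle $W_a(\cQ)\otimes\omega^{pa}$ on $Y_k$.
\end{nota}

The proposition follows from the next lemma and from Proposition \ref{prop-coh}. As in \cite{LS}, the coefficients are realized in a fibre power of $A$. Here the dimension of that power exceeds $p$, and we use \cite{BMS} in place of Fontaine--Laffaille theory.

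\begin{lemm}\label{lem-comp}
Let $i\geq0$. If $H^b(Y_k,\cW_a\otimes\cB)=0$ whenever $a+b=i$, then $H^i\bigl(Y_{\bar\eta},\St_v\otimes(R^1f_*\F_p)^{\otimes t}\bigr)=0$.
\end{lemm}

\begin{proof}
\emph{A projector modulo $p$.} Let $f':\cA'=A^{m_0}\to Y$ and $\cA=\cA'\times_YA^t$. Write the element of Lemma \ref{lem-proj} as $\sum c_g\,g$. Lift each $c_g$ to $\Z$, each $g$ to an integral matrix, and $e_v$ modulo $p$ to an element $e\in\cO_B$. Let $u'$ be the formal sum $\sum c_g[e\cdot g]$ of endomorphisms of $\cA'$, where $g$ is normalized by its action on $H^1$.

Since $p-1>2\dim A$, some formal integral combination $u''$ of multiplications by integers on $A$ acts modulo $p$ as the projector onto degree one. Put $u=u'\otimes(u'')^{\otimes t}$, a formal sum of endomorphisms of $\cA$ over $Y$.

On a finite-dimensional space or a coherent sheaf on $Y_k$, we call \emph{$u$-part} the generalized eigenspace of $u$ for the eigenvalue $1$, and similarly for $u'$. This is an exact functor. On the sheaves $R^j(\cA_{\bar\eta}\to Y_{\bar\eta})_*\F_p$, the element $u$ acts as an idempotent, with image $\St_v\otimes(R^1f_*\F_p)^{\otimes t}$ in degree $w+t$. By the Leray spectral sequence, the group in the statement is the $u$-part of $H^q(\cA_{\bar\eta},\F_p)$, where $q=i+w+t$.

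\emph{From \'etale to de Rham cohomology.} Let $\mathbf C$ be a completed algebraic closure of $W[1/p]$. We reduce modulo $p$ the complex of \cite{BMS} Theorem 1.8. This gives a perfect complex $\mathcal R$ over the valuation ring $\cO_{\mathbf C^\flat}$, functorial in $\cA$, with
$$\mathcal R\otimes\mathbf C^\flat\simeq R\Gamma(\cA_{\bar\eta},\F_p)\otimes\mathbf C^\flat,\qquad\mathcal R\otimes^Lk\simeq R\Gamma_{dR}(\cA_k/k).$$
The torsion-free quotient of $H^q(\mathcal R)$ is a $u$-stable lattice in $H^q(\cA_{\bar\eta},\F_p)\otimes\mathbf C^\flat$. Its reduction is a subquotient of $H^q_{dR}(\cA_k)$. So if $1$ is an eigenvalue of $u$ on $H^q(\cA_{\bar\eta},\F_p)$, it is one on $H^q_{dR}(\cA_k)$, and hence on $\bigoplus_{r+s=q}H^s(\cA_k,\Omega^r)$. It is enough to show that this Hodge cohomology has no $u$-part. We omit the index $k$ for the rest of the proof.

\emph{The factor $A^t$.} Filter $\Omega^\bullet_{\cA}$ by the degree in forms coming from $\cA'$, and push forward to $\cA'$. The relative Hodge cohomology of $\cA/\cA'$ is $f'^*(\bigwedge^*\gr\cH)^{\otimes t}$. In it, $(u'')^{\otimes t}$ cuts out $f'^*\cB$ in degree $t$. We are reduced to the vanishing of the $u'$-part of
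$$\bigoplus_{r+s=i+w}H^s(\cA',\Omega^r_{\cA'}\otimes f'^*\cB).$$

\emph{The factor $\cA'$.} Filtering by the degree in forms coming from $Y$ gives, for each $r$, a spectral sequence of coherent sheaves
$$E_1^{a,s-a}=\Omega^a_Y\otimes R^sf'_*\Omega^{r-a}_{\cA'/Y}\ \Longrightarrow\ R^sf'_*\Omega^r_{\cA'} .$$
Its first differential is the Kodaira--Spencer map, extended as a derivation to $\bigwedge^*\gr(\cH^{m_0})$, cf.\ \cite{Kat} \S1.4. The $u'$-part of the first page is concentrated in the single row $s-a=w-r$, so it degenerates at the second page. Summed over $r$, these rows form the Higgs complex $\bSt(\cQ\oplus\omega)\otimes\Omega_Y^\bullet$.

The tangent bundle is $\Hom(\omega,\cQ)$, so this Higgs complex is associated with the Chevalley--Eilenberg complex of $\fn$ with coefficients in $\bSt$. By Lemma \ref{lem-n}, the $u'$-part of $\bigoplus_{r+s=w+a}R^sf'_*\Omega^r_{\cA'}$ is $\cW_a$. The Leray spectral sequence for $f'$ and the hypothesis now give the required vanishing.
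\end{proof}

\subsection{Vanishing of the coherent cohomology}

The argument below follows Arapura \cite{Ara} in combining the Deligne--Illusie decomposition with a bound on Frobenius pullbacks. That bound is obtained here from the conjugate filtration.

\begin{prop}\label{prop-coh}
Under \eqref{eq-large}, we have $H^b(Y_k,\cW_a\otimes\cB)=0$ for $a+b<d$.
\end{prop}

\begin{proof}
The variety $Y_k$ lifts to $W$ and $d<p$. By \cite{DI}, the complex $\Fr_*\Omega^\bullet_{Y_k}$ is the sum of its cohomology sheaves, and so it has $\cO_{Y_k}$ as a direct summand. Tensoring with $\cW_a\otimes\cB$ and using the projection formula, we see that it is enough to prove
\begin{equation}\label{eq-goal}
H^b(Y_k,\cD\otimes\Fr^*\cW_a)=0\quad\text{for } b<d-a,
\end{equation}
for each of the bundles $\cD=\Omega^r_{Y_k}\otimes\Fr^*\cB$, $0\leq r\leq d$.

Let $\varpi:\PP(H)\to Y_k$ be the bundle of invertible quotients of $H$, with tautological sequence $0\to\cS\to\varpi^*H\to\cO(1)\to0$. The sequence \eqref{eq-conj} defines a section $\sigma$ with $\sigma^*\cS=\Fr^*\cQ$ and $\sigma^*\cO(1)=\omega^p$. Thus
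$$\Fr^*\cW_a=\sigma^*\cE,\qquad\text{where }\cE=W_a(\cS)\otimes\cO(pa).$$
The image of $\sigma$ has codimension $d$, and it is the zero scheme of the map $\varpi^*\Fr^*\cQ\to\cO(1)$. So $\sigma_*\cO_{Y_k}$ has a Koszul resolution with the term $\varpi^*(\bigwedge^s\Fr^*\cQ)(-s)$ in degree $-s$, for $0\leq s\leq d$.

Put $\nu=p-n-1$, so that $\nu>2cn^2\geq d$. We tensor the Koszul resolution with $\varpi^*(\cD\otimes\omega^{-p\nu})\otimes\cE(\nu)$ and obtain a resolution of $\sigma_*(\cD\otimes\Fr^*\cW_a)$. In the notation of Lemma \ref{lem-bott}, we have $R^i\varpi_*\cE(\nu-s)=E^i_{a,\nu-s}(H)$. The group in \eqref{eq-goal} therefore has a filtration by subquotients of the groups
$$H^{b'}\Bigl(Y_k,\ \cD\otimes\textstyle\bigwedge^s\Fr^*\cQ\otimes E^i_{a,\nu-s}(H)\otimes\omega^{-p\nu}\Bigr),\qquad b'+i-s=b .$$
Such a group can be non-zero only under the following two conditions.
\begin{itemize}
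\item We must have $i\geq d-a$, by Lemma \ref{lem-bott}.
\item We must have $b'\geq d$. Indeed, by the same lemma, the product of the first three factors has size at most $(2d+p)+dp+n^2p\leq2n^2p$. Since $p\nu>2cn^2p$, Lemma \ref{lem-size} applies.
\end{itemize}
As $s\leq d$, these conditions force $b\geq d-a$. This proves \eqref{eq-goal}.
\end{proof}

This completes the proof of Proposition \ref{prop-p}, and with it that of Theorem \ref{theo-van}.

\subsection{Counting the torsion}\label{par-count}

We now prove Theorem \ref{theo-main}. Choose $p_0$ so that Theorem \ref{theo-van} holds for both $M$ and $M^\vee$. The group $\Delta$ is the fundamental group of a closed oriented aspherical manifold of dimension $2d$. By Poincar\'e duality and the universal coefficient theorem,
$$H_i(\Delta,M)\simeq H^{2d-i}(\Delta,M),\qquad|H_i(\Delta,M)_{\tors}|=|H^{i+1}(\Delta,M^\vee)_{\tors}|,$$
and $H_i(\Delta,M/\ell)$ is dual to $H^i(\Delta,M^\vee/\ell)$. It is therefore enough to bound $|H^i(\Delta,M)_{\tors}|$ for $i\leq d$ and $\dim H^i(\Delta,M/\ell)$ for $i<d$, and to do the same for $M^\vee$.

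The group $\Gamma'$ acts transitively on $\prod_{v\in S}\Fl_v$, by \S\ref{par-groups}. So Shapiro's lemma identifies the cohomology of $\Delta$ with coefficients in $M$ with that of $\Gamma$ with coefficients in
$$L=M\otimes\Z^{\Gamma/\Gamma'}\otimes\bigotimes_{v\in S}\Z^{\Fl_v}.$$
Let $L^{old}\subset L$ be the sublattice in which every $\Z^{\Fl_v}$ is replaced by $\Old_v$.

\begin{lemm}\label{lem-old}
The inclusion $L^{old}\subset L$ induces isomorphisms
\begin{itemize}
\item $H^i(\Gamma,L^{old}/\ell)\simeq H^i(\Delta,M/\ell)$ for $i<d$ and every prime $\ell$;
\item $H^i(\Gamma,L^{old})_{\tors}\simeq H^i(\Delta,M)_{\tors}$ for $i\leq d$.
\end{itemize}
\end{lemm}

\begin{proof}
Replacing the factors one at a time, we filter $L/L^{old}$ by lattices $\St_v\otimes M\otimes P$. Since the residue characteristics are distinct, each $P$ is as in Theorem \ref{theo-van}. Thus $L/L^{old}$ is a lattice whose reduction modulo any $\ell$ has no cohomology in degrees $<d$.

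The groups $H^i(\Gamma,L/L^{old})$ are finitely generated. They are therefore zero for $i<d$, and torsion-free for $i=d$. Both assertions follow from the long exact sequences.
\end{proof}

Fix a triangulation of $X$ and a basis of $M$. Up to a shift, $L^{old}$ is quasi-isomorphic to $M\otimes\Z^{\Gamma/\Gamma'}\otimes\bigotimes_vC_v^{<d}$. The simplicial cochains of $X$ with values in this complex form a complex $\cK^\bullet$ of free abelian groups, with a natural basis, which computes $H^*(\Gamma,L^{old})$ up to the same shift. It has the following two properties, with constants $c_1,c_2\geq 2$ depending only on $\Gamma$ and $M$.
\begin{itemize}
\item By \eqref{eq-rank}, its total rank is at most $\varrho=c_1[\Gamma:\Delta]\prod_{v\in S}(2^d/p_v)$.
\item In each row of each differential, the sum of the absolute values of the entries is at most $c_2+d|S|$. Indeed the coboundary of $X$ involves a fixed finite set of elements of $\Gamma$, which act by permutation matrices on all factors except $M$. The coboundary of each $C_v^{<d}$ has at most $d$ non-zero entries in a row, all equal to $\pm1$.
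\end{itemize}

The first property and Lemma \ref{lem-old} give assertion (2) of the theorem. For assertion (1) we use Gabber's observation, cf.\ \cite{Sou}. The torsion of a cohomology group of $\cK^\bullet$ embeds in the torsion of the cokernel of a differential. The order of the latter divides every non-zero minor of maximal size. By Hadamard's inequality and Lemma \ref{lem-old}, for $i\leq d$,
$$\log|H^i(\Delta,M)_{\tors}|\leq\varrho\,\log(c_2+d|S|).$$
Finally $\log(c_2+d|S|)=O(2^{|S|})$ and $2^{d+1}=2^n$, so the right-hand side is at most $C\,\varepsilon(S)\,[\Gamma:\Delta]$. This proves Theorem \ref{theo-main}. \qed

\end{document}
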